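# The motivic sphere is 𝔸¹-invariant over fields and Dedekind domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Annala, Hoyois and Iwasa asked whether the unit of their category $\mathrm{MS}_S$ of non-$\mathbb A^1$-invariant motivic spectra is $\mathbb A^1$-invariant when $S$ is regular. We prove this over every field, every Dedekind domain, every valuation ring, and every scheme smooth over one of these. No prime is inverted, and resolution of singularities is not assumed.

## 1. Introduction

The category $\mathrm{MS}_S$ is obtained from Nisnevich sheaves of spectra on $\mathrm{Sm}_S$ by imposing smooth blowup excision and inverting $T=\mathbb P^1/\infty$ [AHI1, AHI2]. It contains crystalline, prismatic and Hodge cohomology. Its $\mathbb A^1$-invariant objects form the Morel–Voevodsky category $\mathrm{SH}(S)$.

Annala, Hoyois and Iwasa ask whether the sphere $\mathbf 1\in \mathrm{MS}_S$ is $\mathbb A^1$-invariant for regular noetherian $S$ [AHI2, Remark 1.6]. The best previous results are the following.

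- Hoyois [Ho] identified $\mathbf 1_{\mathbb Q}^+$ with rational motivic cohomology, which settles that summand.
- Burghardt [Bu] proved invariance after inverting all primes that are not invertible on $S$. This settles characteristic zero. Over $\mathbb F_p$ it requires inverting $p$, and over $\mathbb Z$ it is a rational statement.
- Park [Pa2, Corollary 1.2], building on [Pa1] and on Chen [Ch], proved that $X_+\in\mathrm{MS}_k$ is $\mathbb A^1$-invariant for smooth proper $X$, provided that $k$ is perfect and admits resolution of singularities.

Consider the following condition, which holds for fields and Dedekind domains.

$(*)$ $S$ is smooth and finitely presented over a Prüfer domain of finite Krull dimension.

**Theorem A.** *Suppose that $S$ is, Zariski-locally, a cofiltered limit of affine schemes satisfying $(*)$. Then $X_+\in \mathrm{MS}_S$ is $\mathbb A^1$-invariant for every smooth proper $S$-scheme $X$. In particular, so is $\mathbf 1$.*

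The hypothesis holds for all schemes listed in the abstract. By Popescu's theorem it also holds for all regular noetherian schemes over a field. I do not prove the statement for arbitrary regular schemes of mixed characteristic.

Theorem A follows from a statement about all motivic spectra.

**Theorem B.** *Let $S$ satisfy $(*)$ and let $E\in\mathrm{MS}_S$.*

1. *$E$ is the restriction of a $T$-spectrum of cdh sheaves on finitely presented $S$-schemes.*
2. *There are an $\mathbb A^1$-invariant $E^\dagger\in \mathrm{MS}_S$ and a map $E^\dagger\to E$ that is an equivalence on sections over every smooth proper $S$-scheme.*

The next theorem replaces resolution of singularities. A functor is *finitary* if it sends cofiltered limits with affine transition maps to colimits. Call a finitary Zariski sheaf of spectra on qcqs derived $Y$-schemes *excisive* if it sends every derived pullback of the blowup square of $0\subset\mathbb A^2_{\mathbb Z}$ to a cartesian square.

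**Theorem C.** *Let $Y$ be smooth and finitely presented over a valuation ring of finite rank. If an excisive sheaf $\Phi$ over $Y$ vanishes on all valuation rings of finite rank over $Y$, then $\Phi(Y)=0$.*

**Method.** Our argument resembles the proof of Bachmann's étale rigidity theorem [Ba]. He constructs a substitute for $\mathbb G_m$ on a finer site, together with a comparison map $\sigma$. He then uses proper base change and reduction to stalks to show that every object is already local, and he concludes by a retract argument.

His substitute comes from the pro-étale Kummer tower, which requires $p$ to be invertible. We use towers of modifications instead, whose stalks are valuation rings. This gives a substitute $\sigma\colon W\to\omega W$ for every scheme $W$, and every motivic spectrum turns out to be invariant under $\omega\mathbb A^1$. Section 3 proves the required base change, §4 and §5 carry out the reduction to stalks, and §6 constructs $\omega$.

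## 2. Preliminaries

From now on schemes are qcqs and smooth maps are finitely presented. Sheaves take values in spectra unless stated otherwise. Colimits of Zariski, Nisnevich and cdh sheaves of spectra are computed sectionwise. We write $\mathbb P^1_+=T\oplus\mathbf 1$, where $T$ is the fibre of $\mathbb P^1_+\to\mathbf 1$ and $\mathbf 1$ is included at $\infty$.

We use the following results.

**(R1)** The sections $0,1,\infty\colon\mathbf 1\to\mathbb P^1_+$ are homotopic in $\mathrm{MS}$ [AHI1, Theorem 4.1].

**(R2)** Let $q\colon Y\to X$ be smooth with a closed section $\delta$, and let $\theta\in\mathrm{MS}_X$ be the Thom object of its normal bundle. There is an $\mathrm{MS}_X$-linear transformation $q_\sharp\to\theta\otimes\delta^*$, compatible with base change. Its value on $\mathbf 1$ is Tang's Gysin map $Y_+\to\theta$. For the zero section of $\mathbb P^1_X$, this map induces an equivalence $\mathbb P^1/\infty\to\theta$. See [Ta] and [AHI2, Theorem 2.3, Construction 2.6, Proposition 2.9].

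**(R3)** Equivalences are detected on stalks for:

- sheaves on a spectral space of finite dimension, and Nisnevich sheaves on a scheme of finite dimension [CM, §3];
- cdh sheaves over a scheme of finite valuative dimension, where the stalks are the values on henselian valuation rings [EHIK, Theorem B and §2.1].

Schemes of finite type over an $S$ satisfying $(*)$ have finite valuative dimension, hence finite dimension [EHIK, §2.3].

**(R4)** (Mathew's criterion [EHKSY, Appendix A].) A space-valued functor on animated algebras over a ring is left Kan extended from smooth algebras if it preserves filtered colimits, sends henselian surjections to $\pi_0$-surjections, and preserves the pullback of any two henselian surjections. Smooth affine schemes satisfy these conditions.

**(R5)** A finite set of nonnegative elements of a totally ordered abelian group lies in a monoid generated by finitely many linearly independent positive elements [GR, Theorem 6.1.31].

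### Sequential spectra

Let $\mathcal V$ be a stable presentably symmetric monoidal $\infty$-category, let $T\in\mathcal V$, and put $\Omega=\underline{\mathrm{Hom}}(T,-)$. A *prespectrum* is a sequence $(X_n)$ with maps $X_n\to\Omega X_{n+1}$. It is an *$\Omega$-spectrum* if these maps are equivalences. Call it *cyclic* if the 3-cycle acts on every $\Omega^3X_n$ by a map homotopic to the identity.

The next lemma is a form of Voevodsky's cyclic permutation criterion.

**Lemma 2.1.** *The forgetful functor identifies $\mathcal V[T^{-1}]$ with the full subcategory of cyclic $\Omega$-spectra.*

*Proof.* Let $\mathbb F$ be the groupoid of finite sets, acting on $\mathcal V$ through $T$. For an $\mathbb F$-space $Y$, passing to right adjoints in the bar construction gives
$$\mathcal V\otimes_{\mathrm{PSh}(\mathbb F)}\mathrm{PSh}(Y)=\operatorname{Tot}\operatorname{Fun}(\mathbb F^\bullet\times Y,\mathcal V).$$
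For $Y=\mathbb F^{\rm gp}$ this is $\mathcal V[T^{-1}]$. For $Y=\operatorname{colim}(\mathbb F\xrightarrow{+1}\mathbb F\to\cdots)=\mathbb Z\times B\Sigma_\infty$ it is the category of $\Omega$-spectra.

By the group completion theorem, $\mathbb Z\times B\Sigma_\infty\to\mathbb F^{\rm gp}$ is the plus construction killing the alternating group. Its fibres are acyclic and $\mathcal V$ is stable, so pullback of $\mathcal V$-valued local systems is fully faithful. The image consists of the local systems on which the alternating group acts trivially up to homotopy.

The functor on totalizations is therefore fully faithful, and its image is detected in cosimplicial degree $0$. The local system attached to $(X_n)$ consists of the objects $\Omega^mX_n$ with their permutation actions. Since 3-cycles generate the alternating groups, the lemma follows. ∎

### The class of the diagonal

Let $X=\mathbb P^1_B$ have coordinate $x$. Let $q\colon X\times\mathbb P^1_y\to X$ be the projection, $\delta$ the diagonal section, and $g\colon \mathbb P^1_+\to\theta$ its Gysin map in $\mathrm{MS}_X$. Let $u\colon\mathbf 1\to T$ be the map over $\mathbb P^1_y$ adjoint to the projection $\mathbb P^1_+\to T$.

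**Lemma 2.2.** *The restriction $g|_T\colon T\to\theta$ is an equivalence. Use it to identify $\theta$ with $T$, and put $b=g|_\infty\colon\mathbf 1\to T$. Then $b^2=0$, and for every $F\in\mathrm{MS}_X$ the map*
$$u+b\colon q^*F\to T\otimes q^*F$$
*factors through $\delta_*F$.*

*Proof.* Over $U_1=\{x\ne\infty\}$ use the fibre coordinate $y-x$, and over $U_2=\{x\neq0\}$ use $y^{-1}-x^{-1}$. In both cases $\delta$ becomes the zero section. By (R2), $g|_T$ is locally an equivalence, hence an equivalence.

Moreover, $g$ kills the section $y=\infty$ over $U_1$ and the section $y=0$ over $U_2$. By (R1), $b$ vanishes on both opens. Hence $b^2$ factors through $(X/U_1)\otimes(X/U_2)=0$.

The map $u+b$ is adjoint to $g\otimes F$. By linearity and naturality in (R2), the latter is the composite
$$q_\sharp q^*F\to q_\sharp\delta_*F\to\theta\otimes\delta^*\delta_*F\to\theta\otimes F.$$
Taking adjoints gives the factorization. ∎

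## 3. Extension to derived schemes

Assume that $S$ satisfies $(*)$. For $B\in\mathrm{Sm}_S$, let $\mathrm{Big}(B)$ be the category of finitary Nisnevich sheaves on derived $B$-schemes. By (R3), its equivalences are detected on henselian local rings.

Restriction $r$ to $\mathrm{Sm}_B$ has a left adjoint $L$. It sends the suspension spectrum sheaf $\mathbb S[W]$ of a smooth $B$-scheme $W$ to $\mathbb S[W]$. Checking on these generators shows that $rL=\mathrm{id}$ and that $L$ commutes with smooth pullback. For any map $f$ in $\mathrm{Sm}_S$ we have $rf_*=f_*r$, so the counit gives an exchange map
$$Lf_*=Lrf_*L\longrightarrow f_*L .$$

**Lemma 3.1.** *The exchange map is an equivalence for a closed immersion $i\colon Z\to B$ in $\mathrm{Sm}_S$.*

*Proof.* We may assume that $B$ is affine. Since $i_*$ preserves colimits, it suffices to show that $i_*\mathbb S[W]\in\mathrm{Big}(B)$ lies in the image of $L$ when $W$ is smooth and affine over $Z$.

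For an animated $\mathcal O(B)$-algebra $A$, put $A_Z=A\otimes^{\mathbb L}_{\mathcal O(B)}\mathcal O(Z)$. If $A$ is henselian local, then $A_Z$ is zero or henselian local. Comparing stalks gives
$$i_*\mathbb S[W]\simeq\operatorname{cofib}\big(\mathbb S[B\smallsetminus Z]\to\mathbb S[i_*W]\big),\qquad (i_*W)(A)=W(A_Z).$$
The functor $A\mapsto A_Z$ preserves filtered colimits, henselian surjections, and pullbacks along surjections. By (R4), $i_*W$ is a colimit of smooth $B$-schemes. ∎

Let $\pi\colon\mathbb P^1_B\to B$ be the projection. Since $\Omega X$ is a summand of $\pi_*\pi^*X$, any maps $\pi^*X_n\to\pi^*X_{n+1}$ make $(X_n)$ a prespectrum. For the underlying spectrum $(G_n)$ of $G\in\mathrm{MS}_B$, these maps are multiplication by $u$. Both $L$ and $f_*$ commute with $\pi^*$, so $LG=(LG_n)$ and $f_*LG$ are prespectra.

For a prespectrum $X$, put $X^{\rm st}_n=\operatorname{colim}_k\Omega^kX_{n+k}$. This is an $\Omega$-spectrum. The construction is exact and commutes with $f_*$ and with restriction. A *stable equivalence* is a map inverted by $(-)^{\rm st}$.

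**Proposition 3.2 (base change).** *Let $p\colon\mathbb P^1_B\to B$ be the projection and let $G\in\mathrm{MS}_{\mathbb P^1_B}$. Then $Lp_*G\to p_*LG$ is a stable equivalence.*

*Proof.* For $B'$ smooth over $B$ and $F\in\mathrm{MS}_{\mathbb P^1_{B'}}$, put
$$\Psi(F)=\operatorname{cofib}(Lp_*F_0\to p_*LF_0)\in\mathrm{Big}(B').$$
The functor $\Psi$ is exact and commutes with smooth base change in $B'$. By Lemma 3.1, it kills every object pushed forward along a section of $p$.

The cofibre of the map in the statement has terms $\Psi_n=\Psi(T^{n}\otimes G)$. We show that the double structure map $\Psi_n\to\Omega^2\Psi_{n+2}$ is null.

Take $B'=B\times\mathbb P^1_{y_1}\times\mathbb P^1_{y_2}$, let $x$ be the coordinate on the fibres of $p$, and let $F$ be the pullback of $T^n\otimes G$. Write $u_j$ for the class $u$ in the variable $y_j$. The double structure map is a component of the adjoint of $\Psi(u_2u_1)$, where $u_2u_1\colon F\to T^2\otimes F$.

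Put $c_j=u_j+b$. By Lemma 2.2, multiplication by $c_j$ on $F$ or on $T\otimes F$ factors through a pushforward along the section $x=y_j$. Since
$$u_2u_1=c_2u_1-bc_1+b^2$$
and $b^2=0$, we obtain $\Psi(u_2u_1)=0$. ∎

**Proposition 3.3.** *For $E\in\mathrm{MS}_S$, the $\Omega$-spectrum $\underline E=(LE)^{\rm st}$ is cyclic, has excisive terms, and restricts to $E$ on $\mathrm{Sm}_S$.*

*Proof.* The last assertion follows from $rL=\mathrm{id}$.

Let $f\colon Y\to\mathbb A^2_S$ run through the four corners of the blowup square of the origin. Each $Y$ is smooth over $S$ and is closed in $\mathbb A^2_S$ or in $\mathbb P^1\times\mathbb A^2_S$. Lemma 3.1 and Proposition 3.2 give equivalences
$$(Lf_*E_Y)^{\rm st}\simeq f_*(\underline E|_Y).$$
They are natural in $Y$, because they come from the counit $Lr\to\mathrm{id}$. The square formed by the $f_*E_Y$ is cartesian by smooth blowup excision. Hence so is the square formed by the $f_*(\underline E|_Y)$, which is excisiveness.

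Now apply Proposition 3.2 three times to $(\mathbb P^1_S)^3\to S$ and pass to a summand. This gives a $\Sigma_3$-equivariant equivalence
$$\big(L\,\underline{\mathrm{Hom}}(T^3,E)\big)^{\rm st}\simeq\underline{\mathrm{Hom}}(T^3,\underline E).$$
The 3-cycle acts trivially on the left side because $T$ is invertible in $\mathrm{MS}_S$. ∎

## 4. Proof of Theorem C

Let $(Y_i)$ be a cofiltered system of derived schemes. The space $Y=\lim|Y_i|$ is spectral, with local rings $\mathcal O_y=\operatorname{colim}\mathcal O_{Y_i,y_i}$. A compatible system of sheaves on the $Y_i$ defines a sheaf on $Y$, whose stalks and sections over quasi-compact opens are the corresponding colimits. In particular, an excisive sheaf $\Phi$ defines a sheaf on $Y$ with stalks $\Phi(\mathcal O_y)$.

Fix a valuation ring $V$ of finite rank $n$, with fraction field $K$. For a ring $V[t]\subset R\subset K(t)$ and a finite set $\Sigma\subset K(t)^\times$, let $X(R,\Sigma)$ be the closure in $(\mathbb P^1_R)^\Sigma$ of the $K(t)$-point $(h)_{h\in\Sigma}$. For a subgroup $G\subset K(t)^\times$, put
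$$X(R,G)=\lim_{\Sigma\subset G}X(R,\Sigma),\qquad X_G=X(V[t],G).$$
The local rings of $X(R,G)$ are exactly the localizations at primes of the rings $R[\Gamma]$, where $\Gamma\subset G$ satisfies $\Gamma\cup\Gamma^{-1}=G$. Since $V[t]$ has valuative dimension $n+1$, these spaces have dimension at most $n+1$, and (R3) applies to them.

Well-order the monic irreducible polynomials in $K[t]$ by nondecreasing degree, starting with $t$. Let $G_\alpha$ be generated by $K^\times$ and the first $\alpha$ of them. Thus $X_{G_0}=\mathbb A^1_V$ and $G_1=K^\times t^{\mathbb Z}$.

**Proposition 4.1.** *Let $\Phi$ be excisive over $\mathbb A^1_V$ and zero on valuation rings of finite rank. Then $\Phi$ defines the zero sheaf on every $X_{G_\alpha}$.*

*Proof.* We use induction on $n$. Let $G=G_\alpha$ and $G'=G_{\alpha+1}=G\times\phi^{\mathbb Z}$, and let $R$ be a local ring of $X_G$. We will prove that
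$$\Phi(R)\longrightarrow\Gamma(X(R,G'),\Phi)\quad\text{is an equivalence.}\tag{1}$$

This suffices. By (1) and (R3), the sheaf $\Phi$ on $X_{G_\alpha}$ is the pushforward of the sheaf $\Phi$ on $X_{G_{\alpha+1}}$. At limit ordinals, sections over quasi-compact opens are colimits. By transfinite induction, the sheaf on $X_{G_\alpha}$ is the pushforward of the sheaf on $X_{K(t)^\times}$. The latter vanishes, because its local rings are valuation rings of finite rank.

Put
$$M=R\cap G,\qquad U=M^\times,\qquad I=R\cap G\phi,\qquad J=IR.$$
Then $M\cup M^{-1}=G$, and $I$ is nonempty and totally ordered by divisibility. If $I$ contains a unit of $R$, then $X(R,G')=\operatorname{Spec}R$ and (1) is clear. We therefore assume $I\subset\mathfrak m_R$.

**Step 1: $W=R/J$ is a valuation ring of $K_\phi=K[t]/(\phi)$.**

We use the degree argument of Milnor and Tate [Mi, §2]. Let $d=\deg\phi$, and let $\rho$ denote reduction modulo $\phi$. Let $s\colon K_\phi\to K[t]$ choose the representative of degree $<d$. It is additive, and $s(K_\phi^\times)\subset G$.

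Let $N\subset G$ be generated by the elements of $G$ of the form $1+g\phi$ with $g\in G$. For $a,a'\in K_\phi^\times$ we have
$$s(a)s(a')-s(aa')=e\phi\quad\text{with }\deg e<d,$$
so $s$ induces a homomorphism $K_\phi^\times\to G/N$. It is surjective, because a monic generator $\psi$ of $G$ of degree $d$ equals $s\rho(\psi)+\phi$. Hence $N=\ker(\rho\colon G\to K_\phi^\times)$.

Let $h=1+g\phi$ be a generator of $N$. If $h\in R$, then $h-1\in I$. If $h^{-1}\in R$, then $1-h^{-1}=h^{-1}g\phi\in I$. Thus $N\subset 1+J$, and in particular $N\subset U$.

It follows that
$$W:=\rho(M)\cup\{0\}=\{a\in K_\phi: s(a)\in R\}$$
is closed under products and sums. It is a valuation ring of $K_\phi$ containing $V$, so it has rank at most $n$. Moreover, $s\colon W\to R/J$ is a ring homomorphism.

The ring $R$ is a localization of its subring $R_0$ generated by $M$ and $t$. Here either $t\in M$ or $t=\phi\in I$. Checking on generators gives $\rho(R_0)\subset W$ and $a\equiv s\rho(a)\pmod J$ for $a\in R_0$. If such an $a$ is a unit in $R$, then $s\rho(a)\in U$, so $\rho(a)\in W^\times$. Thus $\rho$ extends to a map $R/J\to W$, which is inverse to $s$.

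**Step 2: two derived tensor products.**

Let $P\subset G'$ be the monoid generated by $M$ and $I$. It is the filtered union of the monoids $M\times x^{\mathbb N}$ for $x\in I$. Hence $\mathbb Z[P]/(I)=\mathbb Z[M]$, and
$$R\otimes^{\mathbb L}_{\mathbb Z[P]}\mathbb Z[M]=\operatorname*{colim}_{x\in I}R/x=W.\tag{2}$$
Grade $G'$ by the exponent of $\phi$, and use subscripts for graded parts.

Let $Q\subset G'$ be a submonoid containing $P$, with $Q\cup Q^{-1}=G'$. Let $\mathfrak r$ be the radical of the ideal $IQ$ of $Q$. Since $Q$ is totally ordered by divisibility, $\mathfrak r$ is prime or equal to $Q$. We claim:

(a) $R\otimes^{\mathbb L}_{\mathbb Z[P]}\mathbb Z[Q]$ is the subring $R[Q]$ of $K(t)$.

(b) If $\mathfrak r\ne Q$, then $\Phi$ vanishes on all local rings of $\bar R=R\otimes^{\mathbb L}_{\mathbb Z[P]}\mathbb Z[Q]/(\mathfrak r)$.

*Proof of (a).* Let $A\subset Q$ be a finitely generated $P$-subset, generated in degrees at most $a$. Since $P$ is generated in degrees $0$ and $1$, the set $A_{\ge a}$ is the nested union of the free $P$-sets $Ph$ for $h\in A_a$. So $\mathbb Z[A_{\ge a}]$ is flat over $\mathbb Z[P]$.

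The quotient $\mathbb Z[A]/\mathbb Z[A_{\ge a}]$ has a finite filtration with graded pieces $\mathbb Z[A_j]$. These are killed by $I$. They are flat over $\mathbb Z[M]$, because each $A_j$ is a nested union of free $M$-sets.

By (2), $R\otimes^{\mathbb L}_{\mathbb Z[P]}\mathbb Z[A]$ is an iterated extension of a flat $R$-module and flat $W$-modules. It is therefore discrete and has no $M$-torsion. Passing to the colimit, the same holds for $A=Q$. Inverting $M$ turns $P$ into $G\phi^{\mathbb N}$, and turns $Q$ into $G\phi^{\mathbb N}$ or $G'$. So the tensor product embeds in a localization of $R$, which proves (a).

*Proof of (b).* Put $F=Q\smallsetminus\mathfrak r$. Then $\mathbb Z[Q]/(\mathfrak r)=\mathbb Z[F]$ and $F=F^{\rm gp}\cap Q$.

First, $\mathfrak r_0=\mathfrak r\cap G$ is nonempty unless $F=F_0$. Indeed, if $\mathfrak r_0=\emptyset$ then $G\subset F^{\rm gp}$. If also $F\neq F_0$, then $F^{\rm gp}$ has finite index in $G'$. A power of an element of $I$ would then lie in $F$, a contradiction.

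The monoid $Q_0$ is a localization of $M$, and its prime ideal $\mathfrak r_0$ is a nested union of principal ideals. Step 1 identifies $G/U$ with the value group of $W$. Consequently
$$W'=W\otimes^{\mathbb L}_{\mathbb Z[M]}\mathbb Z[F_0]$$
is the quotient of a localization of $W$ by the prime ideal generated by $\mathfrak r_0$, and $F_0$ maps onto $W'\smallsetminus0$. By (2),
$$\bar R=W'\otimes^{\mathbb L}_{\mathbb Z[F_0]}\mathbb Z[F].$$

If $F=F_0$, then $\bar R=W'$ is a valuation ring of finite rank, and (b) holds by hypothesis.

Otherwise $\mathfrak r_0\ne\emptyset$, so $W'$ has rank less than $n$. Write $F^{\rm gp}=F_0^{\rm gp}\times \tau^{\mathbb Z}$ with $\tau\in F$, and put $K'=\operatorname{Frac}W'$. Each $F_j$ is a nested union of free $F_0$-sets. Hence $\bar R$ is discrete and flat over $W'$, and it is the subring of $K'[\tau^{\pm1}]$ generated by $W'[\tau]$ and the image $\Gamma$ of $F$. We have $\Gamma\cup\Gamma^{-1}=K'^\times \tau^{\mathbb Z}$. The local rings of $\bar R$ are therefore local rings of the space $X_{G_1}$ formed over $W'$, and the induction hypothesis proves (b).

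**Step 3: toric models.**

A *chart* is a submonoid $C=C_0\times x^{\mathbb N}\subset P$, where $x\in I$, $U\subset C_0\subset M$, and $C_0/U\cong\mathbb N^m$. By (R5), $P$ is the filtered union of its charts. The scheme $\operatorname{Spec}\mathbb Z[C]$ is an affine space over $\mathbb Z[U]$. In a smooth toric scheme over $\mathbb Z[U]$, a *stratum* means the orbit closure attached to a cone.

A *model* is a chart together with a map $Y\to\operatorname{Spec}\mathbb Z[C]$ that is a composite of blowups of codimension-two strata on which $x$ vanishes. Write $Y'\ge Y$ if $C'\supset C$ and the induced monomial map lifts to $Y'\to Y$. Say that $Y$ *resolves* $h\in C^{\rm gp}$ if $h$ or $h^{-1}$ is regular on each affine toric open.

Every finite subset of $G'$ is resolved by a model with an arbitrarily large chart. To see this, enlarge the chart so that each unresolved element, or its inverse, has the form $h=x^a/c$ with $a>0$ and $c\in C_0$. Then apply Goward's algorithm [Go] to each $h$ in turn, as follows.

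Write $\operatorname{div}h=\sum a_iD_i$. Among the intersecting pairs with $a_i>0>a_j$, choose one that maximizes
$$\big(\max(a_i,|a_j|),\ \min(a_i,|a_j|)\big)$$
lexicographically, and blow up $D_i\cap D_j$. This removes that pair and creates only pairs with smaller invariant, so the process terminates. Each centre is allowed, because $a_i>0$ forces $x$ to vanish on $D_i$.

To lift a map to a given model, it suffices to resolve the finitely many ratios of local equations of its centres. Hence the models form a directed set.

For $Z\subset Y$, put $Z_R=Z\times^{\mathbb L}_{\mathbb Z[C]}\operatorname{Spec}R$. Let $z\in\lim_Y|Y_R|$. Let $Q_Y$ be the monoid of the smallest affine toric open of $Y$ containing the image of $z$. Then $Q=\bigcup Q_Y$ is as in Step 2. By (a), $\mathcal O_z$ is a localization of $R[Q]\subset K(t)$.

So neither the limit space nor its local rings change if each $Y_R$ is replaced by the closure of its point $\operatorname{Spec}K(t)$. These closures and the schemes $X(R,\Sigma)$, for $\Sigma\subset G'$, are mutually cofinal. By (R3),
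$$\lim_Y|Y_R|=X(R,G'),\qquad \operatorname*{colim}_Y\Phi(Y_R)\simeq\Gamma(X(R,G'),\Phi).\tag{3}$$

**Step 4: excision relative to the boundary.**

For a union of strata $Z\subset Y$, put $\Phi\langle Z\rangle=\lim\Phi(Z'_R)$, where the limit runs over the strata $Z'\subset Z$. This equals $\Phi(Z_R)$ when $Z$ is a stratum, and it satisfies Mayer–Vietoris for unions. Let $H_Y$ be the union of the strata on which $x$ vanishes. We claim that the square
$$\begin{array}{ccc}\Phi(R)&\to&\Phi(R/x)\\ \downarrow&&\downarrow\\ \Phi(Y_R)&\to&\Phi\langle H_Y\rangle\end{array}\tag{4}$$
is cartesian. This is trivial for $Y=\operatorname{Spec}\mathbb Z[C]$.

Let $\beta\colon\tilde Y\to Y$ be the blowup of a codimension-two stratum $D\subset H_Y$. For a union of strata $Z$, let $\epsilon(Z)$ be the total fibre of
$$\begin{array}{ccc}\Phi\langle Z\rangle&\to&\Phi\langle Z\cap D\rangle\\ \downarrow&&\downarrow\\ \Phi\langle\beta^{-1}Z\rangle&\to&\Phi\langle\beta^{-1}(Z\cap D)\rangle .\end{array}$$
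Clearly $\epsilon(Z)=0$ if $Z\subset D$.

For any other stratum $Z$, with strict transform $\tilde Z$, we have $\beta^{-1}Z=\tilde Z\cup\beta^{-1}(Z\cap D)$. By Mayer–Vietoris we may replace the bottom row with $\Phi\langle\tilde Z\rangle\to\Phi\langle\tilde Z\cap\beta^{-1}D\rangle$. The map $\tilde Z\to Z$ is an isomorphism or the blowup of a codimension-two stratum. So $\epsilon(Z)=0$, because $\Phi$ is excisive.

By Mayer–Vietoris, $\epsilon$ vanishes on all unions of strata. Taking $Z=Y$ and $Z=H_Y$ shows that $\beta$ does not change the fibre of the bottom row of (4). This proves the claim.

The square (4) is functorial in the model: for $Y'\ge Y$, send a stratum of $Y'$ to the smallest stratum of $Y$ containing its image. In the colimit, the upper right corner becomes $\Phi(W)=0$. In view of (3), it remains to show that $\operatorname{colim}_Y\Phi\langle H_Y\rangle=0$.

**Step 5: the boundary term vanishes.**

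Applying the definition of $\Phi\langle H_Y\rangle$ to the opens of $Y_R$ gives a sheaf $\partial_Y$. These sheaves define a sheaf $\partial$ on $X(R,G')$. By (R3), it suffices to show that each stalk $\partial_z$ vanishes.

Let $Q_Y$, $Q$ and $\mathfrak r$ be attached to $z$ as above. The strata in $H_Y$ through the image of $z$ correspond to the prime ideals $\mathfrak p\subset Q_Y$ containing $x$. Thus
$$\partial_{Y,z}=\lim_{\mathfrak p\ni x}\Phi_{Y}(\mathfrak p),\qquad \Phi_Y(\mathfrak p):=\Phi\big(\mathcal O_{Y_R,z}\otimes^{\mathbb L}_{\mathbb Z[Q_Y]}\mathbb Z[Q_Y]/(\mathfrak p)\big).$$
If $\mathfrak r=Q$, then $x$ is a unit of $Q_Y$ for all large $Y$, and $\partial_z=0$.

Otherwise there are projections $\partial_{Y,z}\to\Phi_Y(\mathfrak r\cap Q_Y)$, natural in $Y$. The ideal $\mathfrak r\cap Q_Y$ is finitely generated. For large $Y'\ge Y$, with chart coordinate $x'$, each generator has a power divisible by $x'$ in $Q_{Y'}$. Every prime of $Q_{Y'}$ containing $x'$ then contains $\mathfrak r\cap Q_Y$.

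This gives a map $\Phi_Y(\mathfrak r\cap Q_Y)\to\partial_{Y',z}$ whose composites with the two projections are the transition maps. The projections therefore induce an equivalence on colimits. So $\partial_z$ is the value of $\Phi$ on a local ring of $\bar R$, and it vanishes by (b).

This proves (1) and the proposition. ∎

*Proof of Theorem C.* Call a map $f\colon Y\to Y'$ *good* if $f_*$ preserves the property that an excisive sheaf vanishes on valuation rings of finite rank. Good maps are closed under composition.

The projection $\mathbb A^1_{Y'}\to Y'$ is good by Proposition 4.1. Étale maps are good by (R3), since an étale scheme over a valuation ring of finite rank has finite dimension and its local rings are valuation rings.

Hence $\Phi$ vanishes on every quasi-compact open of $Y$ that is étale over an affine space over the base. Zariski descent finishes the proof. ∎

## 5. Extension to the cdh site

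Let $S$ satisfy $(*)$, and let $\mathcal F\in\mathrm{Big}(S)$ be excisive. Let $\mathcal F^{\rm cdh}$ be the cdh sheafification of its restriction to finitely presented classical $S$-schemes. We extend it finitarily to all classical $S$-schemes [EHIK, §2.1].

**Proposition 5.1.** *The map $\mathcal F(Y)\to\mathcal F^{\rm cdh}(Y)$ is an equivalence if $Y$ is smooth over $S$, or smooth over a valuation ring over $S$.*

Special cases, such as differential forms in characteristic $p$, appear in [EM].

*Proof.* For a derived $S$-scheme $Y$, put
$$\Phi(Y)=\operatorname{fib}\big(\mathcal F(Y)\to\mathcal F^{\rm cdh}(Y_{\rm cl})\big).$$
The classical truncation of a derived blowup square is an abstract blowup square. So $\Phi$ is an excisive Nisnevich sheaf. It vanishes on henselian valuation rings, since these are points of the cdh topos. By (R3) it vanishes on all valuation rings of finite rank, and Theorem C applies.

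Every valuation ring over $S$ is a filtered union of valuation rings of finite rank over $S$, because $S$ has finite valuative dimension. This proves the second case.

In the first case, the local rings of $Y$ are local rings of smooth schemes over valuation rings of finite rank. So all Zariski stalks of $\Phi$ on $Y$ vanish, and (R3) applies. ∎

For a finitely presented $S$-scheme $X$, put
$$\mathcal C(X)=\mathrm{Shv}_{\rm cdh}(\mathrm{Sch}^{\rm fp}_X;\mathrm{Sp})[T^{-1}].$$
There is a canonical symmetric monoidal functor $\mathrm{MS}_X\to\mathcal C(X)$.

*Proof of Theorem B(1).* Take $\underline E$ from Proposition 3.3 and put $\hat E_n=(\underline E_n)^{\rm cdh}$. Apply Proposition 5.1 to $(\mathbb P^1_V)^k$ for henselian valuation rings $V$. By (R3), the natural map
$$(\Omega^k\underline E_n)^{\rm cdh}\to\Omega^k\hat E_n$$
is an equivalence. The cases $k=1$ and $k=3$ show that $\hat E$ is a cyclic $\Omega$-spectrum. By Lemma 2.1 it is an object of $\mathcal C(S)$, and by Proposition 5.1 it restricts to $E$ on $\mathrm{Sm}_S$. ∎

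## 6. A substitute for the affine line

In this section all schemes are classical and finitely presented over $S$, except for spectra of valuation rings.

For every map $f\colon Y\to X$ there are adjunctions $f_\sharp\dashv f^*\dashv f_*$ between $\mathcal C(Y)$ and $\mathcal C(X)$. The functor $f_\sharp$ satisfies base change and the projection formula. These facts hold for slices of a topos, and they persist under stabilization and inversion of $T$. Write $[Y]=f_\sharp\mathbf 1$.

Let $U\subset X$ be a quasi-compact open, with finitely presented closed complement $Z$. Put
$$\mathbf 1_{X,U}=\operatorname{cofib}([Z]\to\mathbf 1)\in\mathcal C(X).$$
It is an idempotent algebra, because $Z\times_XZ=Z$. It commutes with pullback. By cdh descent it depends only on $U$, and $\mathbf 1_{X,U}\otimes\mathbf 1_{X,U'}=\mathbf 1_{X,U\cap U'}$.

The next lemma is a version of the usual proof of duality from a class of the diagonal.

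**Lemma 6.1.** *Let $p\colon\mathbb P^1_X\to X$ be the projection and let $F\in\mathcal C(X)$. Then the map $F\to p_*(p^*F\otimes\mathbf 1_{\mathbb P^1,\mathbb A^1})$ is an equivalence.*

*Proof.* Let $Y=\mathbb P^1_X\times_X\mathbb P^1_X$, with projections $q_1,q_2$ and diagonal $\delta\colon\Delta\to Y$. We recall Tang's construction of the Gysin map of $\delta$; see [Ta] or [Ho, §4].

Let $\tilde Y$ be the blowup of $Y\times\mathbb P^1$ along $\Delta\times0$. Let $D$ be the exceptional divisor and $Y_0$ the strict transform of $Y\times0$. There is a cofibre sequence
$$D/(D\cap Y_0)\to\tilde Y/Y_0\to(Y\times\mathbb P^1)/(Y\times0),$$
whose first term is the Thom object. The homotopy (R1) lifts the section $Y\times1\to\tilde Y/Y_0$ to the first term. This lift is the Gysin map.

All these schemes lie over $Y$, the divisor $D$ lies over $\Delta$, and the homotopy is pulled back from the base. The same construction therefore works in $\mathcal C(Y)$. It gives a map $\gamma\colon\mathbf 1\to\delta_\sharp\theta$ such that $q_{1\sharp}\gamma\colon\mathbb P^1_+\to\theta$ is the image of the Gysin map. By Lemma 2.2, its restriction $a\colon T\to\theta$ is an equivalence.

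For $A\in\mathcal C(\mathbb P^1_X)$, the map $\gamma$ induces a natural map
$$\mu_A\colon p^*p_\sharp A=q_{1\sharp}q_2^*A\to q_{1\sharp}(\delta_\sharp\theta\otimes q_2^*A)=\theta\otimes A.$$
For $A=p^*K$ with $K\in\mathcal C(X)$, this map is $(q_{1\sharp}\gamma)\otimes p^*K$.

Given $f\colon p^*K\to A$, let $\nu(f)$ be the composite
$$T\otimes K\to p_\sharp p^*K\xrightarrow{p_\sharp f} p_\sharp A.$$
By naturality, $\mu_A\circ p^*\nu(f)=a\otimes f$. Hence $\nu$ is injective on homotopy classes.

Now take $A=p^*F\otimes\mathbf 1_{\mathbb P^1,\mathbb A^1}$. Then $p_\sharp A=(\mathbb P^1/\infty)\otimes F$, and the composite
$$[K,F]\to[p^*K,A]\xrightarrow{\ \nu\ }[T\otimes K,T\otimes F]$$
is the bijection $T\otimes-$. Since $\nu$ is injective, the first map is bijective for every $K$. ∎

We now pass to a site of pairs. Such sites, and the interval $\square$ below, come from the theories of motives with modulus and logarithmic motives [KMSY, BPØ]. The notation $\dagger$ follows [AHI2].

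Let $\mathcal P$ be the category of pairs $(X,U)$ as above. A morphism $(X',U')\to(X,U)$ is a map $X'\to X$ carrying $U'$ into $U$. Give $\mathcal P$ the topology generated by the following families, which are stable under pullback:

- the families $\{(X_i,U\times_XX_i)\to(X,U)\}$, where $\{X_i\to X\}$ is a cdh cover;
- the empty family over each $(X,\emptyset)$.

For a scheme $W$, let $\omega W$ be the sheaf of sets associated with $(X,U)\mapsto\mathrm{Hom}_S(U,W)$. The functor $\omega$ preserves finite limits. There is a natural map
$$\sigma_W\colon(W,W)\to\omega W.$$

**Lemma 6.2.**

1. *The functor $\omega$ sends cdh covers to jointly epimorphic families.*
2. *If $W$ is a quasi-compact open in a proper $S$-scheme $\bar W$, then $(\bar W,W)\to\omega W$ is an isomorphism after sheafification.*

*Proof.* Fix $(X,U)$. By (R3), a sieve on $X$ is cdh covering if every map $\operatorname{Spec}V\to X$ from a henselian valuation ring factors through a member of the sieve.

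The open $U_V\subset\operatorname{Spec}V$ is either empty or the spectrum of a nonzero localization of $V$. Such a localization is again a henselian valuation ring. In the nonempty case, a map $U_V\to W$ therefore lifts along any cdh cover of $W$. In the situation of (2), it also extends uniquely to $\operatorname{Spec}V\to\bar W$, by the valuative criterion.

By finite presentation, emptiness, lifts, extensions and equalities of extensions all spread out to some $X'\to X$ through which $\operatorname{Spec}V$ factors. Pairs with empty open are covered by the empty family. This proves local surjectivity in (1) and (2), and local injectivity in (2). ∎

*Proof of Theorem B(2).* Let $\mathcal C(X,U)$ be the category of $\mathbf 1_{X,U}$-modules, that is, the quotient of $\mathcal C(X)$ by the localizing ideal generated by $[Z]$. A morphism of pairs $f$ satisfies $f^{-1}Z\subset Z'$, so pullback preserves these ideals. Thus $\mathcal C(X,U)$ is a presheaf of commutative $\mathcal C(S)$-algebras on $\mathcal P$.

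For $F\in\mathcal C(S)$, we obtain a presheaf
$$H_F(X,U)=\pi_{X*}(\pi_X^*F\otimes\mathbf 1_{X,U})\in\mathcal C(S),$$
where $\pi_X\colon X\to S$ is the structure map. It is a module over the presheaf of commutative algebras $H_{\mathbf 1}$.

The presheaf $H_F$ vanishes when $U=\emptyset$. For $X'\to X$ we have
$$H_F(X',U\times_XX')=\pi_{X*}\underline{\mathrm{Hom}}([X'],\pi_X^*F\otimes\mathbf 1_{X,U}),$$
which satisfies cdh descent in $X'$. Hence $H_F$ is a sheaf. Extend it to all sheaves of spaces $\mathcal Y$ on $\mathcal P$ by sending colimits to limits.

Write $\square=(\mathbb P^1,\mathbb A^1)$, and abbreviate $(\mathbb P^1,\mathbb P^1)$ to $\mathbb P^1$. The natural maps
$$H_F(\mathcal Y)\to H_F(\square\times\mathcal Y),\qquad H_{\mathbf 1}(\mathbb P^1)\otimes H_F(\mathcal Y)\to H_F(\mathbb P^1\times\mathcal Y)\tag{5}$$
are equivalences. For representable $\mathcal Y$, the first is Lemma 6.1, and the second holds because $[\mathbb P^1]=\mathbf 1\oplus T$ is dualizable. The general case follows by taking limits.

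The second equivalence gives $\Omega H_F\simeq T^{-1}\otimes H_F$. Since $H_{\mathbf 1}$ is commutative, the resulting equivalence $\Omega^3H_F\simeq(T^{-1})^{\otimes3}\otimes H_F$ is $\Sigma_3$-equivariant. Hence
$$A_n(\mathcal Y)=\operatorname{map}(\mathbf 1,T^n\otimes H_F(\mathcal Y))$$
is a cyclic $\Omega$-spectrum.

Take $F=\hat E$. On smooth $S$-schemes, $W\mapsto A(W,W)$ is then the underlying spectrum of $E$. Define
$$E^\dagger_n(W)=A_n(\omega W).$$
By Lemma 6.2(1) and left exactness of $\omega$, each $E_n^\dagger$ is a cdh sheaf. In particular it satisfies Nisnevich descent and smooth blowup excision. By Lemma 6.2(2), we have $\omega\mathbb P^1=\mathbb P^1$ and $\omega\mathbb A^1=\square$. Since $\omega$ preserves products, (5) shows that $E^\dagger$ is an $\mathbb A^1$-invariant cyclic $\Omega$-spectrum.

By Lemma 2.1, $E^\dagger$ is an object of $\mathrm{MS}_S$, and $\sigma$ induces a map $E^\dagger\to E$ in $\mathrm{MS}_S$. For proper $W$, the map $\sigma_W$ is an isomorphism of sheaves by Lemma 6.2(2). So $E^\dagger_n(W)\to E_n(W)$ is an equivalence for smooth proper $W$. ∎

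## 7. Proof of Theorem A and consequences

*Proof of Theorem A.* Suppose first that $S$ satisfies $(*)$, and apply Theorem B(2) to $E=X_+$. Since $X$ is smooth and proper, the identity of $E$ lifts to a map $E\to E^\dagger$. So $E$ is a retract of an $\mathbb A^1$-invariant object, and is itself $\mathbb A^1$-invariant.

In general the assertion is Zariski-local, so let $S=\lim S_i$ with each $S_i$ affine and satisfying $(*)$. We must show that
$$\operatorname{map}_{\mathrm{MS}_S}\big((\mathbb A^1/0)\otimes W_+,\ T^n\otimes X_+\big)=0$$
for all $W\in\mathrm{Sm}_S$ and all $n$.

Smooth schemes, properness, and the squares defining $\mathrm{MS}$ all descend to a finite stage. Hence $\mathrm{MS}_S=\operatorname{colim}\mathrm{MS}_{S_i}$ as compactly generated categories; compare [Pa2, §7]. The displayed spectrum is therefore a filtered colimit of the corresponding spectra over the $S_i$, which vanish. ∎

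**Corollary 7.1.** *Let $S$ be as in Theorem A.*

1. *Every colimit of dualizable objects of $\mathrm{MS}_S$ lies in $\mathrm{SH}(S)$.*
2. *The algebraic cobordism spectrum $\mathrm{MGL}\in\mathrm{MS}_S$ of [AHI1] is Voevodsky's $\mathrm{MGL}$.*
3. *The bigraded homotopy groups of the spheres in $\mathrm{MS}_S$ and $\mathrm{SH}(S)$ agree. In particular, for every field $k$ and every integer $n$,*
$$[\mathbf 1,(\Sigma^{-1}T)^{\otimes n}]_{\mathrm{MS}_k}\cong K^{MW}_n(k).$$

*Proof.* If $D$ is dualizable, then
$$\underline{\mathrm{Hom}}(\mathbb A^1/0,D)=\underline{\mathrm{Hom}}(\mathbb A^1/0,\mathbf 1)\otimes D=0.$$
Invariant objects are closed under colimits, which gives (1). The spectrum $\mathrm{MGL}$ is a colimit of dualizable objects [AHI2, §7], and its $\mathbb A^1$-localization is Voevodsky's spectrum [AHI1]. This gives (2). Part (3) follows from Theorem A and Morel's computation in $\mathrm{SH}(k)$ [Mo]. ∎

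## References

[AHI1] T. Annala, M. Hoyois, R. Iwasa, *Algebraic cobordism and a Conner–Floyd isomorphism for algebraic K-theory*, J. Amer. Math. Soc. 38 (2025), 243–289.

[AHI2] T. Annala, M. Hoyois, R. Iwasa, *Atiyah duality for motivic spectra*, arXiv:2403.01561.

[Ba] T. Bachmann, *Rigidity in étale motivic stable homotopy theory*, Algebr. Geom. Topol. 21 (2021).

[BPØ] F. Binda, D. Park, P. A. Østvær, *Triangulated categories of logarithmic motives over a field*, Astérisque 433 (2022).

[Bu] V. Burghardt, *Loyalty of the affine line in motivic homotopy theory*, arXiv:2610.11802.

[Ch] X. Chen, *Logarithmic Suslin rigidity and comparisons of logarithmic motives*, arXiv:2611.39983.

[CM] D. Clausen, A. Mathew, *Hyperdescent and étale K-theory*, Invent. Math. 225 (2021).

[EHIK] E. Elmanto, M. Hoyois, R. Iwasa, S. Kelly, *Cdh descent, cdarc descent, and Milnor excision*, arXiv:2002.11647.

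[EHKSY] E. Elmanto, M. Hoyois, A. Khan, V. Sosnilo, M. Yakerson, *Modules over algebraic cobordism*, Forum Math. Pi 8 (2020).

[EM] E. Elmanto, M. Morrow, *Motivic cohomology of equicharacteristic schemes*, arXiv:2309.08463.

[Go] R. Goward, *A simple algorithm for principalization of monomial ideals*, Trans. Amer. Math. Soc. 357 (2005).

[GR] O. Gabber, L. Ramero, *Almost ring theory*, Lecture Notes in Math. 1800, Springer, 2003.

[Ho] M. Hoyois, *Remarks on the motivic sphere without $\mathbb A^1$-invariance*, arXiv:2410.16757.

[KMSY] B. Kahn, H. Miyazaki, S. Saito, T. Yamazaki, *Motives with modulus, I*, Épijournal Géom. Algébrique 5 (2021).

[Mi] J. Milnor, *Algebraic K-theory and quadratic forms*, Invent. Math. 9 (1970).

[Mo] F. Morel, *$\mathbb A^1$-algebraic topology over a field*, Lecture Notes in Math. 2052, Springer, 2012.

[Pa1] D. Park, *On the log motivic stable homotopy groups*, Homology Homotopy Appl. 27 (2025), 1–15.

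[Pa2] D. Park, *Motivic spectra are logarithmic*, arXiv:2612.15717.

[Ta] L. Tang, *The $\mathbf P^1$-motivic Gysin map*, arXiv:2604.24888.
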